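# Conditional Lyapunov theorems for II₁ factors: Pimsner–Popa bases and the multivariable carpenter conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be a subalgebra of uniform infinite index in a II₁ factor $M$. We prove exact Lyapunov theorems for the conditional expectation onto $N$. We deduce that a separable $M$ has an orthonormal basis of unitaries over $N$, and that every finite-dimensional subspace of $M$ has a unitary conjugate exactly orthogonal to $N$. We also prove the multivariable carpenter conjecture of Massey and Ravichandran. In finite index, we show that a subfactor has a two-sided Pimsner–Popa basis if and only if it is extremal. This answers a question of Jones for bases that are not required to be orthonormal.

## 1. Known results and new results

Throughout, $(M,\tau)$ is a II₁ factor and $N\subset M$ is a unital von Neumann subalgebra. We write $E$ for the trace-preserving expectation onto $N$, and $e$ for the projection of $L^2(M)$ onto $L^2(N)$.

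A family $(m_i)$ in $M$ is *orthonormal* if $E(m_i^*m_j)=\delta_{ij}1$. It is a *(Pimsner–Popa) basis* if $\sum m_iem_i^*=1$, that is, if $x=\sum m_iE(m_i^*x)$ for all $x\in M$.

Following Popa [P2], $N$ has *uniform infinite index* if $M\nprec_MN$. Examples are all abelian subalgebras and all irreducible subfactors of infinite index.

### Unitary bases

Kadison asked in 1967 whether every II₁ factor has an orthonormal basis of unitaries over $\mathbb C$. This was proved in 2026 by He, Tang, Xu and Zhang [HTZ, HTXZ].

Popa raised the relative problem in [P2, §3.5]. In infinite index, unitary bases were known in special situations, such as crossed products and subfactors containing a Cartan subalgebra of $M$. Bisch and Cáceres [BC, §6] showed that a subfactor with an infinite unitary basis has uniform infinite index. We prove the converse, for arbitrary subalgebras.

**Theorem A.** *Suppose $M$ has separable predual and $N$ has uniform infinite index. Then every finite orthonormal family of unitaries extends to an infinite orthonormal basis of unitaries of $M$ over $N$.*

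### Orthogonalization

Popa's orthogonalization problem [P2, §§3.2–3.4] asks when a subalgebra has a unitary conjugate on which $E=\tau(\cdot)1$. Under uniform infinite index, Popa solved it approximately, equivalently in an ultrapower [P2, Corollary 1.2 and Lemma 2.3].

For such subfactors, the exact result was known for two-dimensional algebras [BC]. For masas it was known in finite dimensions [MR, WFY]. The two-dimensional problem for extremal subfactors of finite index was settled in [C].

**Theorem B.** *Suppose $N$ has uniform infinite index.*

1. *For every finite-dimensional subspace $V\subset M$ there is a unitary $u\in M$ with $E(uxu^*)=\tau(x)1$ for all $x\in V$.*
2. *There is a hyperfinite II₁ subfactor $R\subset M$ with $E(x)=\tau(x)1$ for all $x\in R$.*

### The carpenter problem

Every positive contraction in $N$ is the expectation of a projection when $N$ is a masa (Ravichandran [R]) or a subfactor of uniform infinite index [BC].

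For masas, Massey and Ravichandran [MR, §1] conjectured that any tuple of positive contractions is the expectation of a tuple of *commuting* projections. They proved this for tuples with finite spectrum, and in general up to an arbitrarily small norm error. The next theorem contains their conjecture and both one-variable results.

**Theorem C.** *Suppose $N$ has uniform infinite index. For any commuting positive contractions $a_1,\dots,a_n\in N$ there are commuting projections $P_1,\dots,P_n\in M$ with $E(P_i)=a_i$.*

### Two-sided bases

A basis $(m_i)$ is *two-sided* if $(m_i^*)$ is also a basis. Jones asked whether every extremal subfactor of finite index has one; see [BG1] and [BGu, §3]. Positive answers were known for special classes, including regular subfactors and depth-two subfactors with simple relative commutant [BG1, BG2].

**Theorem D.** *A finite-index inclusion of II₁ factors has a finite two-sided basis if and only if it is extremal. In that case it has a basis of self-adjoint elements whose cardinality is bounded in terms of the index alone.*

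**What remains open.** In [BGu], Jones's question is phrased for orthonormal bases, which forces the index to be an integer. That stronger version is not settled here. Neither is Popa's question on unitary orthonormal bases in finite integer index.

### Method

The starting point is an argument of Kalogerias and Pougkakiotis [KP, Lemma 4]. They round a constant to an indicator while preserving its integrals against uncountably many functions $\zeta(H)F_i$. These functions form a finitely generated module over the conditioning algebra. Conditional nonatomicity leaves more unknowns than equations, so the module has annihilators on every nonnegligible set. The Kingman–Robertson theorem [KR] then gives exact rounding.

Uniform infinite index is the noncommutative form of conditional nonatomicity. A literal translation would require annihilators in every corner of $M$. As noted in [BC], their existence is not known even for the single constraint $E(y)=0$.

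We get around this in two ways. In §3, a dimension count produces annihilators up to a small *operator-norm* error, which can be removed exactly inside the open unit ball. In §5, an approximate annihilator is multiplied by coefficients from $N$, so that its second-order effect corrects the current error. Theorem D uses only the splicing of solutions supported on disjoint pieces of the conditioning algebra.

## 2. Random unitaries

**In §§2–6, $N$ has uniform infinite index.** For every nonzero projection $g\in M$ we then have $gMg\nprec_MN$, directly from the definition of intertwining by corners. Popa's criterion ([P1, Theorem 2.1]; [BO, Theorem F.12]) gives the following.

> **(H)** For every nonzero projection $g\in M$, finite set $F\subset M$ and $\delta>0$, there is a unitary $v\in gMg$ with $\|E(avb)\|_2\le\delta$ for all $a,b\in F$.

This is all we use. Clearly (H) passes to $qNq\subset qMq$ for nonzero projections $q\in N$.

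We write $\operatorname{Av}$ for the mean of a random variable taking finitely many values.

**Lemma 1.** *For every finite $F\subset M$ and $\delta>0$ there is a finitely valued random unitary $s\in M$ such that:*

1. *$s$ and $\sqrt{-1}\,s$ have the same law;*
2. *$\|\operatorname{Av}(sxs^*)-\tau(x)1\|\le\delta$ and $\|\operatorname{Av}(s^*xs)-\tau(x)1\|\le\delta$ for $x\in F$;*
3. *every value of $s$ satisfies $\|E(asb)\|_2\le\delta$ for $a,b\in F$.*

*Proof.* Dixmier's averaging theorem gives a finitely valued random unitary $w$ with $\|\operatorname{Av}(wxw^*)-\tau(x)1\|\le\delta$ for $x\in F$. Let $w'$ be an independent copy of $w$.

By (H), choose a unitary $v$ with $\|E(aw^*vw'b)\|_2\le\delta$ for all $a,b\in F$ and all values of $w,w'$. Put $s=\zeta w^*vw'$, where $\zeta$ is an independent uniform fourth root of unity.

Properties 1 and 3 are clear. The two estimates in property 2 follow by averaging first over $w'$ and first over $w$, respectively. ∎

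## 3. A conditional Lyapunov theorem

The next lemma upgrades a $2$-norm annihilator to an operator-norm annihilator. It averages errors with disjoint supports, as in the Lyapunov theorem for $c_0$ of Kadets and Schechtman [KS].

**Lemma 2.** *Given a finite $F\subset M$ and $\varepsilon>0$, there is $\delta>0$ with the following property. If $v\in M$ is a contraction with $\|E(avb)\|_2\le\delta$ for all $a,b\in F$, then there is a contraction $z\in M$ with*
$$\|z-v\|_2\le\varepsilon,\qquad \|E(azb)\|\le\varepsilon\quad(a,b\in F).$$

*Proof.* By scaling, assume that $F$ consists of $n$ contractions. Fix an integer $L\ge3/\varepsilon$. We construct projections $0=r_0\le r_1\le\dots\le r_L$ in $N$ and contractions $z_1,\dots,z_L$ in $M$.

Given $r_{l-1}$, let $1-p_l$ be the join of the right supports of the elements $r_{l-1}a$, $a\in F$. Let $1-q_l$ be the join of the left supports of the elements $br_{l-1}$, $b\in F$. Then
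$$r_{l-1}ap_l=0=q_lbr_{l-1},\qquad \tau(1-p_l),\ \tau(1-q_l)\le n\tau(r_{l-1}).$$
Put $z_l=p_lvq_l$, so that
$$\|z_l-v\|_2\le2\sqrt{n\tau(r_{l-1})}.$$
Each of the $n^2$ contractions $c=E(az_lb)$ satisfies
$$r_{l-1}c=0=cr_{l-1},\qquad \|c\|_2\le\delta+2\sqrt{n\tau(r_{l-1})}.\tag{1}$$

Let $r_l$ be the join of $r_{l-1}$ and the spectral projections of all these $|c|$ and $|c^*|$ for the interval $(1/L,\infty)$. Chebyshev's inequality gives
$$\tau(r_l)\le\tau(r_{l-1})+2n^2L^2\Big(\delta+2\sqrt{n\tau(r_{l-1})}\Big)^2.$$
Hence $\tau(r_L)\le C(n,L)\delta^2$. For small enough $\delta$, every $z_l$ is therefore within $\varepsilon$ of $v$ in $2$-norm.

By construction, $\|c(1-r_l)\|$ and $\|(1-r_l)c\|$ are at most $1/L$. Put $f_l=r_l-r_{l-1}$. By (1), $r_lcr_l=f_lcf_l$, and so
$$\|E(az_lb)-f_lE(az_lb)f_l\|\le2/L.$$
The $f_l$ are mutually orthogonal, so $\|\sum_lE(az_lb)\|\le1+2=3$. Take $z=L^{-1}\sum_lz_l$. ∎

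Fix an orthonormal family $a_1,\dots,a_m\in M$, possibly empty. We now find exact annihilators of the module $\sum a_iN$.

**Lemma 3.** *Let $x\in M$ with $\|x\|<1$, let $G\subset M$ be finite, and let $\varepsilon>0$. There is $y\in M$ such that*
$$E(a_i^*y)=0\ \ (i\le m),\qquad \|E(b^*y)\|\le\varepsilon\ \ (b\in G),$$
$$\|x+y\|<1,\qquad \|y\|_2\ge\tfrac14\tau(1-|x|).$$

*Proof.* Put $c=(1-|x^*|)^{1/2}$, $c'=(1-|x|)^{1/2}$ and $t=\tau(c^2)=\tau(c'^2)>0$. Let $x=w|x|$ be the polar decomposition. For any contraction $z$,
$$x+czc'=\begin{pmatrix}|x^*|^{1/2}&c\end{pmatrix}\begin{pmatrix}w&0\\0&z\end{pmatrix}\begin{pmatrix}|x|^{1/2}\\c'\end{pmatrix}$$
is a contraction. Consequently
$$\|x+\tfrac12czc'\|\le\tfrac12(1+\|x\|)<1.\tag{2}$$

By Lemma 1, we can make
$$\operatorname{Av}\|csc'\|_2^2=\tau\big(c^2\operatorname{Av}(sc'^2s^*)\big)$$
arbitrarily close to $t^2$. At the same time, every value of $s$ can be made to satisfy the hypothesis of Lemma 2 for any prescribed finite set and tolerance.

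Apply Lemma 2 to a value of $s$ maximizing $\|csc'\|_2$. For any $\varepsilon'>0$, we obtain a contraction $z$ with
$$\|czc'\|_2\ge\tfrac34t,\qquad \|E(b^*czc')\|\le\varepsilon'\quad(b\in G\cup\{a_1,\dots,a_m\}).$$
Set
$$y=\tfrac12\Big(czc'-\sum_ia_iE(a_i^*czc')\Big).$$
Orthonormality gives $E(a_i^*y)=0$. The subtracted sum has norm at most $\varepsilon'\sum\|a_i\|$. In view of (2), the other three conclusions hold when $\varepsilon'$ is small. ∎

**Theorem 4 (conditional Lyapunov theorem).** *Let $a_1,\dots,a_m$ be orthonormal, $\|x\|<1$, $F\subset M$ finite, and $\varepsilon>0$. There is a unitary $u\in M$ with*
$$E(a_i^*u)=E(a_i^*x)\quad(i\le m),\qquad \|E(b^*(u-x))\|\le\varepsilon\quad(b\in F).$$

*Proof.* Put $x_0=x$. Apply Lemma 3 to $x_n$, with $G=F\cup\{y_0,\dots,y_{n-1}\}$ and tolerance $\varepsilon_n=2^{-n-1}\varepsilon$. Call the result $y_n$, and put $x_{n+1}=x_n+y_n$.

We have $|\tau(y_j^*y_l)|\le\varepsilon_l$ for $j<l$. Thus, for $n<n'$,
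$$\Big|\,\|x_{n'}-x_n\|_2^2-\sum_{n\le l<n'}\|y_l\|_2^2\Big|\le2\sum_{l\ge n}l\varepsilon_l.$$
The $x_n$ are contractions, so taking $n=0$ shows that $\sum\|y_l\|_2^2<\infty$. The same inequality then shows that $(x_n)$ is Cauchy in $2$-norm. Its limit $u$ is a contraction in $M$.

Moreover,
$$\tau(1-x_n^*x_n)\le2\tau(1-|x_n|)\le8\|y_n\|_2\longrightarrow0.$$
Hence $u^*u=1$, and $u$ is unitary because $M$ is finite. The constraints hold for every $x_n$. They pass to $u$ because operator-norm balls are closed in $2$-norm. ∎

## 4. Proof of Theorem A

The idea of building a basis from a Lyapunov theorem comes from the scalar case [HTZ].

**Claim.** *Given $\xi\in M$ and $\varepsilon>0$, every finite orthonormal family of unitaries has a finite extension $\mathcal U$ of the same kind such that $\xi$ is within $\varepsilon$ of $\sum_{u\in\mathcal U}uN$ in $2$-norm.*

Let $\mathcal U_0$ be the given family, and put $r_0=\xi-\sum_{u\in\mathcal U_0}uE(u^*\xi)$. By scaling, assume $\|r_0\|\le1$. Put $R_k=\sqrt{k+1}$.

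We construct orthonormal families $\mathcal U_k$ of unitaries and elements $r_k\in\xi+\sum_{u\in\mathcal U_k}uN$ such that
$$E(u^*r_k)=0\ \ (u\in\mathcal U_k),\qquad \|r_k\|\le R_k,\qquad h_k:=E(r_k^*r_k)\le1.$$

If $r_k=0$, stop. Otherwise apply Theorem 4 to $\mathcal U_k$, with $x=r_k/(4R_k)$, $F=\{r_k\}$ and tolerance $\|h_k\|_2/(12R_k)$. We obtain a unitary $v$ such that $\mathcal U_{k+1}=\mathcal U_k\cup\{v\}$ is orthonormal and $b=E(v^*r_k)$ satisfies
$$\Big\|b-\frac{h_k}{4R_k}\Big\|\le\frac{\|h_k\|_2}{12R_k}.$$
In particular,
$$\|b\|\le\frac1{3R_k}\le R_{k+1}-R_k,\qquad \|b\|_2\ge\frac{\|h_k\|_2}{6R_k}\ge\frac{\tau(h_k)}{6R_k}.$$

Put $r_{k+1}=r_k-vb$. Then $h_{k+1}=h_k-b^*b$, and the inductive conditions persist. Also,
$$\tau(h_{k+1})\le\tau(h_k)-\frac{\tau(h_k)^2}{36(k+1)}.$$
The harmonic series diverges, so $\|r_k\|_2^2=\tau(h_k)\to0$. This proves the claim.

Choose a $2$-norm dense sequence $(\xi_n)$ in $M$ in which each term occurs infinitely often. Apply the claim successively to $\xi_n$ with $\varepsilon=1/n$.

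For the resulting family $(u_i)$, the mutually orthogonal spaces $u_iL^2(N)$ span $L^2(M)$. Hence $\sum u_ieu_i^*=1$. The family is infinite, because Theorem 4 with $x=0$ extends every finite one. ∎

## 5. Exact orthogonalization

**Theorem 5.** *Let $X_1,\dots,X_k\in M$ be self-adjoint, with $\tau(X_i)=0$, $\tau(X_iX_j)=\delta_{ij}$ and $\|X_i\|\le K$. Let $a_1,\dots,a_k\in N$ be self-adjoint, with*
$$\tau(a_i)=0,\qquad \|a_i\|\le\rho:=\frac1{6kK}.$$
*Then there is a unitary $u\in M$ with $E(uX_iu^*)=a_i$ for all $i$, and*
$$\|u-1\|_2\le C(k,K)\Big(\sum_i\|E(X_i)-a_i\|_2^2\Big)^{1/4}.$$

*Proof.* Note that $K\ge1$. Put
$$\mu_i=E(X_i)-a_i,\qquad \sigma^2=\sum_i\|\mu_i\|_2^2,\qquad \theta=\sum_i|\mu_i|.$$
Then $\tau(\mu_i)=0$, $\|\mu_i\|\le2K$, and $\|\theta\|_2\le\sum\|\mu_i\|_2\le\sqrt k\,\sigma$. Assume $\sigma>0$. As in [BC], we reduce the error by a fixed factor at a cost of order $\sqrt\sigma$, and then iterate.

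**The perturbation.** For each of the $2k$ indices $(j,\pm)$, set
$$T_{j,\pm}=(\mu_j)_\pm\in N,\qquad D_{j,\pm}=1\mp X_j/K,$$
where $(\mu_j)_\pm\ge0$ are the positive and negative parts. Thus $0\le D_{j,\pm}\le2$ and $\tau(D_{j,\pm})=1$.

Choose one pair $(T,D)$ uniformly at random, and independently take $s$ from Lemma 1. For $0<\eta\le1$, put
$$y=\sqrt\eta\,T^{1/2}sD^{1/2},\qquad h=y+y^*,\qquad w=\exp(\sqrt{-1}\,h).$$
Then
$$\|h\|\le4\sqrt{\eta K},\qquad \|h\|_4^2\le8\eta\sigma.\tag{3}$$

Let $\sigma'$ be the error for the tuple $X_i'=wX_iw^*$. Below, $o(1)$ denotes a quantity that can be made arbitrarily small by the choice of $s$, with all other data fixed. Constants in $O(\cdot)$ depend only on $k$ and $K$.

**Expansion of the error.** Since $\mu_i\in N$,
$$\sigma'^2=\sigma^2+2\sum_i\tau\big(\mu_i(X_i'-X_i)\big)+\sum_i\|E(X_i'-X_i)\|_2^2.\tag{4}$$
Hölder's inequality and (3) give
$$\|[h,[h,X_i]]\|_2\le4K\|h\|_4^2=O(\eta\sigma),\qquad \|[h,[h,[h,X_i]]]\|_2=O(\eta^{3/2}\sigma).$$
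Write $\{x,z\}=xz+zx$. Taylor's formula yields, in $2$-norm,
$$X_i'-X_i=\sqrt{-1}\,[h,X_i]+\Big(hX_ih-\tfrac12\{h^2,X_i\}\Big)+O(\eta^{3/2}\sigma).$$

By Lemma 1(3), $\|E([h,X_i])\|_2=o(1)$. So the last sum in (4) is at most $O(\eta^2\sigma^2)+o(1)$.

By Lemma 1(1), $\operatorname{Av}h=0$, and the quadratic terms containing $y$ twice or $y^*$ twice have mean zero. By Lemma 1(2),
$$\operatorname{Av}\Big(hX_ih-\tfrac12\{h^2,X_i\}\Big)=\frac\eta{2k}Y_i+o(1),$$
where
$$Y_i=\sum_{(T,D)}\Big(\tau(DX_i)T+\tau(TX_i)D-\tfrac12\{T,X_i\}-\tfrac12\tau(T)\{D,X_i\}\Big).$$
Summing each of the four terms, and using $\tau(\mu_j)=0$ in the last, we find
$$Y_i=-\frac{\mu_i}K+\Big(\tau(\theta X_i)1-\frac1K\sum_j\tau(\mu_jX_i)X_j\Big)-\tfrac12\{\theta,X_i\}-\tau(\theta)X_i.\tag{5}$$

**The mean error decreases.** We estimate the four contributions of (5) to $\sum_i\tau(\mu_iY_i)$. We use $\tau(zX_i)=\tau(z(\mu_i+a_i))$ for $z\in N$.

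- The first contribution is $-\sigma^2/K$.
- The second is $-K^{-1}\sum_{i,j}B_{ij}B_{ji}$, where $B_{ij}=\tau(\mu_j\mu_i)+\tau(\mu_ja_i)$ is real. The sum $\sum B_{ij}B_{ji}$ is the squared Hilbert–Schmidt norm of the symmetric part of $B$, minus that of its antisymmetric part. The matrix $(\tau(\mu_j\mu_i))$ is symmetric. So this contribution is at most $K^{-1}\sum_{i,j}\tau(\mu_ja_i)^2\le k\rho\sigma^2$.
- The third is $-\sum_i\tau(\theta\mu_i^2)-\frac12\sum_i\tau(\{\mu_i,\theta\}a_i)\le k\rho\sigma^2$.
- The fourth is $-\tau(\theta)\big(\sigma^2+\sum_i\tau(\mu_ia_i)\big)\le k\rho\sigma^2$.

Their total is at most $-\sigma^2/(2K)$. Therefore
$$\operatorname{Av}\sigma'^2\le\Big(1-\frac\eta{2kK}+O(\eta^{3/2})\Big)\sigma^2+o(1).$$
Fix a small $\eta=\eta(k,K)$, and then choose $s$. Some value of $w$ satisfies
$$\sigma'\le\kappa\sigma,\qquad \|w-1\|_2\le\|h\|_4\le\sqrt{8\sigma},$$
where $\kappa=\kappa(k,K)<1$.

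**Iteration.** The hypotheses on $(X_i)$ are invariant under unitary conjugation. Repeating the step gives unitaries $w_n$ with $\|w_n-1\|_2\le\sqrt{8\kappa^n\sigma}$, and errors tending to zero. We take $w_n=1$ once the error vanishes. The products $w_n\cdots w_0$ converge in $2$-norm to a unitary with the required properties. ∎

### Proof of Theorem B

For part 1, apply Theorem 5 with $a_i=0$ to an $L^2$-orthonormal basis of the trace-zero self-adjoint elements of $\mathbb C1+V+V^*$.

For part 2, suppose $B\cong M_n(\mathbb C)$ is a unital subfactor on which $E=\tau(\cdot)1$. Let $(e_{ij})$ be its matrix units, and put $P=B'\cap M$.

For any projection $f\in P$ of trace $1/2$, there is $v\in P$ with $vv^*=f$, $v^*v=1-f$, and all $\|E(e_{ij}v)\|_2$ arbitrarily small. Indeed, take any $v_0\in P$ with these supports and put
$$v=v_0\sum_le_{l1}we_{1l},$$
where $w$ is supplied by (H) with $g=(1-f)e_{11}$. The norms $\|E(e_{ij}v^*)\|_2$ are then small too, by taking adjoints.

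Apply this once to obtain $v'$. Apply it again with $f=(1+v'+v'^*)/2$ to obtain $v$. The elements $1$, $v$, $v^*$ and $v'+v'^*=2f-1$ span a copy of $M_2(\mathbb C)$ in $P$. Thus $B$ lies in a copy $\widetilde B$ of $M_{2n}(\mathbb C)$ on whose unit ball $\|E(x)-\tau(x)1\|_2$ is arbitrarily small.

Theorem 5, with $k=4n^2-1$ and $K=\sqrt{2n}$, now gives a unitary $u$ arbitrarily close to $1$ in $2$-norm such that $E=\tau(\cdot)1$ on $u\widetilde Bu^*$.

Inductively, we obtain unital embeddings $\pi_l:M_2(\mathbb C)^{\otimes l}\to M$ with
$$E(\pi_l(x))=\operatorname{tr}(x)1,\qquad \|\pi_{l+1}(x\otimes1)-\pi_l(x)\|_2\le2^{-l}\|x\|.$$
Their pointwise limit is a trace-preserving $*$-homomorphism on the union of these matrix algebras. Its image generates the required $R$. ∎

## 6. Proof of Theorem C

**Proposition 6.** *If $b_1,\dots,b_\ell\in N$ are commuting positive elements with sum $1$, there are projections $p_1,\dots,p_\ell\in M$ with sum $1$ and $E(p_j)=b_j$.*

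*Proof.* The joint spectrum of $(b_j)$ lies in the probability simplex. Partition the simplex into countably many Borel sets $\Omega$, each with an index set $J$ and a number $m>0$ such that:

- on $\Omega$, the coordinates outside $J$ vanish and those in $J$ are at least $m$;
- $\Omega$ has diameter at most $m/(6\ell^2)$ in the supremum norm.

Let $q\in N$ be the spectral projection of one such set, and assume $q\ne0$. It suffices to solve the problem for $(b_jq)$ in $qNq\subset qMq$. The solutions can then be added, since $E$ is normal. The case $|J|=1$ is trivial.

Put $\alpha_j=\tau(b_jq)/\tau(q)\ge m$ for $j\in J$. Choose projections $(p_j^0)_{j\in J}$ in $M$ with sum $q$ and normalized traces $\alpha_j$.

Choose real functions $f_1,\dots,f_{|J|-1}$ on $J$ which, together with $1$, form an orthonormal basis of $L^2(J,\alpha)$. They are bounded by $K=m^{-1/2}$. Set
$$X_i=\sum_{j\in J}f_i(j)p_j^0,\qquad c_i=\sum_{j\in J}f_i(j)b_jq=\sum_{j\in J}f_i(j)(b_j-\alpha_j)q.$$
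The $X_i$ satisfy the hypotheses of Theorem 5 in $qMq$. The $c_i$ have trace zero, and
$$\|c_i\|\le\ell K\frac m{6\ell^2}=\frac1{6\ell K}.$$

Theorem 5 gives a unitary $u\in qMq$ with $E(uX_iu^*)=c_i$. Also $E(\sum_jup_j^0u^*)=q=\sum_jb_jq$. Since $1$ and the $f_i$ span all functions on $J$, it follows that $E(up_j^0u^*)=b_jq$ for every $j\in J$. For $j\notin J$, use the zero projection. ∎

To prove Theorem C, apply Proposition 6 to
$$b_S=\prod_{i\in S}a_i\prod_{i\notin S}(1-a_i),\qquad S\subset\{1,\dots,n\}.$$
The projections $P_i=\sum_{S\ni i}p_S$ commute, and $E(P_i)=\sum_{S\ni i}b_S=a_i$. ∎

## 7. Proof of Theorem D

Now let $N\subset M$ be II₁ factors of finite index $d$. Let $M_1=\langle M,e\rangle$, with normalized trace $\tau$. Let $J$ be the canonical conjugation on $L^2(M)$, and put $\gamma(z)=Jz^*J$ for $z\in N'\cap M_1$. We use three published facts.

**(F1)** [PP1] There is a basis with $\lceil d\rceil$ elements. We have $M_1e=Me$, and $\|y\|^2\le d\|ye\|^2$ for $y\in M$. Compression by a nonzero projection of $N$ preserves the index.

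**(F2)** [PP1, PP2] The inclusion is extremal if and only if the anti-automorphism $\gamma$ of $N'\cap M_1$ preserves $\tau$. Indeed, $\tau\circ\gamma$ is the restriction of the trace of $N'=JM_1J$, and extremality passes from $N\subset M$ to $N\subset M_1$.

**(F3)** (Popa's paving theorem [P3].) Let $Q\subset P$ be II₁ factors of finite index, $x\in P$ and $\varepsilon>0$. There is a partition of $1$ into projections $q_1,\dots,q_r\in Q$, with $r$ bounded in terms of $\varepsilon$ and $[P:Q]$ alone, such that
$$\Big\|\sum_sq_sxq_s-E_{Q'\cap P}(x)\Big\|\le\varepsilon\|x-E_{Q'\cap P}(x)\|.$$

For $x\in M$ and $z\in M_1$ we have $\tau(zxex^*)=d^{-1}\langle z\hat x,\hat x\rangle$. Since $\widehat{x^*}=J\hat x$, it follows that
$$\tau(zx^*ex)=\tau(\gamma(z)xex^*)\qquad(z\in N'\cap M_1).\tag{6}$$
Summing (6) over a two-sided basis gives $\tau=\tau\circ\gamma$. This recovers the known necessity of extremality.

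Assume from now on that the inclusion is extremal. Call $Z\in M_1$ *balanced* if $\tau(zZ)=\tau(z)\tau(Z)$ for all $z\in N'\cap M_1$. Every element of the factor $N$ is balanced.

**Lemma 7.** *There is $k=k(d)$ with the following property. Let $p,q\in N$ be nonzero projections with $\tau(p)\le2\tau(q)$. Let $Z\in M_1$ be balanced, with $0\le Z\le p$. Then there are $x_1,\dots,x_k\in pMq$, of norm at most $\sqrt d$, such that $\sum x_iex_i^*=Z$. Moreover, $W=\sum x_i^*ex_i$ is balanced, $\tau(W)=\tau(Z)$, and*
$$\Big\|W-\frac{\tau(Z)}{\tau(q)}q\Big\|\le\frac13.$$

*Proof.* Let $b_1,\dots,b_{\lceil d\rceil}$ be a basis of $pMp$ over $pNp$. The operator $\sum b_ieb_i^*$ is the identity on $\operatorname{span}(pMpN)=pM$ and vanishes on $(1-p)M$. Hence it equals $p$.

Choose partial isometries $v_1,v_2\in N$ with $v_1v_1^*+v_2v_2^*=p$ and $v_l^*v_l\le q$. By (F1), there are unique $y_{il}\in M$ with
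$$y_{il}e=Z^{1/2}b_iv_le.$$
By uniqueness they lie in $pMq$. They satisfy $\sum y_{il}ey_{il}^*=Z$, so $\|y_{il}\|^2\le d$.

Thus $W_0=\sum y_{il}^*ey_{il}$ is a positive element of $qM_1q$ of norm at most $4d^2$. By (6) and (F2), it is balanced and has trace $\tau(Z)$. Its expectation onto
$$(qNq)'\cap qM_1q=(N'\cap M_1)q$$
is therefore $\frac{\tau(Z)}{\tau(q)}q$.

Apply (F3) to $W_0$ and the inclusion $qNq\subset qM_1q$, of index $d^2$, with $\varepsilon=1/(12d^2)$. Take the elements $y_{il}q_s$ as the $x$'s, adding zeros if necessary.

The $q_s$ commute with $e$, so $\sum xex^*=Z$. Also $W=\sum_sq_sW_0q_s$, which satisfies the norm estimate. It is balanced with trace $\tau(Z)$, because the $q_s$ commute with $N'\cap M_1$. ∎

We now push the error into smaller and smaller corners, a device familiar from Fack and de la Harpe's work on commutators [FH].

Put $t_j=2^{-j-1}$ for $j\ge1$. Choose a partition $(p_j)_{j\ge1}$ of $1$ in $N$ with
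$$\tau(p_1)=t_1,\qquad \tau(p_{j+1})=t_j+t_{j+1}=\tfrac32t_j.$$
These traces sum to $1$, and $\tau(p_j)\le2\tau(p_{j+1})$.

Start with $Z_1=p_1$. Suppose $Z_j$ is balanced, $0\le Z_j\le p_j$ and $\tau(Z_j)=t_j$. Lemma 7 gives elements $x_i^{(j)}\in p_jMp_{j+1}$ and a balanced element $W_j\in p_{j+1}M_1p_{j+1}$ of trace $t_j$, with
$$\|W_j-\tfrac23p_{j+1}\|\le\tfrac13.$$
Then $Z_{j+1}=p_{j+1}-W_j$ satisfies the inductive conditions.

Put $m_i^{(j)}=x_i^{(j)}+x_i^{(j)*}$. Since $p_{j+1}ep_j=0$, the cross terms vanish and
$$\sum_{i=1}^km_i^{(j)}em_i^{(j)}=Z_j+W_j.$$

The elements $m_i^{(j)}$ are uniformly bounded and supported on $p_j+p_{j+1}$. For $j$ of a fixed parity, these projections are mutually orthogonal, and they commute with $e$. Therefore the strong sums
$$m_i'=\sum_{j\text{ odd}}m_i^{(j)},\qquad m_i''=\sum_{j\text{ even}}m_i^{(j)}$$
are self-adjoint elements of $M$, and
$$\sum_{i=1}^k\big(m_i'em_i'+m_i''em_i''\big)=\sum_{j\ge1}(Z_j+W_j)=\sum_{j\ge1}p_j=1.$$
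These $2k$ elements form a basis. It is two-sided because they are self-adjoint. ∎

## References

- [BC] D. Bisch, J. Cáceres, *The Carpenter property for subfactors of uniform infinite index*, arXiv:2611.02006.
- [BG1] K. C. Bakshi, V. P. Gupta, *On orthogonal systems, two-sided bases and regular subfactors*, arXiv:1904.05612.
- [BG2] K. C. Bakshi, V. P. Gupta, *A few remarks on Pimsner–Popa bases and regular subfactors of depth 2*, arXiv:2102.01462.
- [BGu] K. C. Bakshi, S. Guin, *On Pimsner–Popa orthonormal basis and Popa's relative dimension of projections*, arXiv:2311.13820.
- [BO] N. Brown, N. Ozawa, *C\*-Algebras and Finite-Dimensional Approximations*, AMS, 2008.
- [C] J. Cáceres, *The relative dimension set of an extremal subfactor of finite index*, arXiv:2611.02336.
- [FH] T. Fack, P. de la Harpe, *Sommes de commutateurs dans les algèbres de von Neumann finies continues*, Ann. Inst. Fourier 30 (1980).
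- [HTXZ] Y. He, Q. Tang, Z. Xu, T. Zhang, *The solution to Kadison's problem on orthonormal bases of unitaries for type II₁ factors*, arXiv:2608.18405.
- [HTZ] Y. He, Q. Tang, T. Zhang, *The separable case of Kadison's problem on orthonormal bases of unitaries for type II₁ factors*, arXiv:2605.15006.
- [KP] D. Kalogerias, S. Pougkakiotis, *Strong duality in risk-constrained nonconvex functional programming*, arXiv preprint, first version June 2022.
- [KR] J. F. C. Kingman, A. P. Robertson, *On a theorem of Lyapunov*, J. London Math. Soc. 43 (1968).
- [KS] V. Kadets, G. Schechtman, *Lyapunov's theorem for ℓₚ-valued measures*, Algebra i Analiz 4 (1992).
- [MR] P. Massey, M. Ravichandran, *Multivariable Schur–Horn theorems*, Proc. London Math. Soc. 112 (2016); arXiv:1411.4457.
- [P1] S. Popa, *Strong rigidity of II₁ factors arising from malleable actions of w-rigid groups, I*, Invent. Math. 165 (2006).
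- [P2] S. Popa, *Asymptotic orthogonalization of subalgebras in II₁ factors*, arXiv:1707.07317.
- [P3] S. Popa, *On the paving size of a subfactor*, Pure Appl. Math. Q. 19 (2023).
- [PP1] M. Pimsner, S. Popa, *Entropy and index for subfactors*, Ann. Sci. École Norm. Sup. 19 (1986).
- [PP2] M. Pimsner, S. Popa, *Iterating the basic construction*, Trans. Amer. Math. Soc. 310 (1988).
- [R] M. Ravichandran, *The Schur–Horn theorem in von Neumann algebras*, arXiv:1209.0909.
- [WFY] S. Wen, J. Fang, Z. Yao, *A stronger version of Dixmier's averaging theorem and some applications*, J. Funct. Anal. (2024).
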